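\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\IP}{\mathbf P}
\newcommand{\IC}{\mathbf C}
\newcommand{\IK}{\mathbf K}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\mathfrak d}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{subsct}[theorem]{}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Invariant curves of a general vector field]
{A Zariski general vector field on the projective plane
leaves no curve invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jouanolou proved that the vector fields of degree $m\geq2$ on the complex
projective plane which leave an algebraic curve invariant lie in a countable
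union of hypersurfaces. We prove that they lie in a single algebraic
hypersurface. This follows from an answer to Poincar\'e's question that
excludes only finitely many ratios of eigenvalues. Assume the singularities of
a vector field are non-nilpotent, and none has ratio of eigenvalues $p/q$ with
$p,q$ positive integers and $pq\leq cm^6$, where $c$ is an absolute constant.
If the field leaves some curve invariant, then it leaves invariant a nodal
curve of degree at most $m+1$. Unless it has a Liouvillian first integral, all
its irreducible invariant curves are of this kind. The proof uses an auxiliary
polynomial in the local first integral at a dicritical point and in its first
two derivatives.
\end{abstract}
\maketitle

\section{Introduction}

Let $\IP^2$ be the complex projective plane, and $X$ a vector field of degree
$m\geq2$ on it, that is, a global section of $T_{\IP^2}(m-1)$. An algebraic
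curve is \emph{invariant} if $X$ is tangent to it. Poincar\'e \cite{P} asked
for a bound on the degrees of the invariant curves. As Esteves stresses in
\cite{E}, the purpose of a bound is to make the search for these curves a
finite problem, and one would like it to depend on $m$ alone.

Such a bound exists under local hypotheses. Cerveau and Lins Neto \cite{CL}
showed that a \emph{nodal} invariant curve, one with at most ordinary nodes,
has degree at most $m+2$, and at most $m+1$ if it is irreducible. Carnicer
\cite{C} obtained the bound $m+2$ for curves that avoid the \emph{dicritical}
singularities of $X$, those with infinitely many invariant branches. In the
presence of dicritical singularities the degree can be arbitrarily large, even
if the analytic types of the singularities are fixed \cite{LN2}, and even if
there is no rational first integral \cite{MO}.

Most vector fields have no invariant curve at all. Those with an invariant
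curve of a given degree form a Zariski closed set, and Jouanolou \cite{J} found
a field outside all these sets. Lins Neto \cite{LN1} proved that the complement
of their union contains a dense set which is open in the classical topology.
See \cite{GN} for a real Zariski open set, in any dimension, and \cite{CP} for
Jouanolou's theorem on other varieties. These results leave open whether the
union is Zariski dense. The open sets are obtained by discarding all fields
with a positive rational ratio of eigenvalues at some singularity, and these
fields are Zariski dense. We settle the question.

\begin{theorem}\label{zariski}
For each $m\geq2$ there is a non-empty Zariski open subset of
$H^0(\IP^2,T_{\IP^2}(m-1))$, defined over $\mathbf Q$, whose members leave no
algebraic curve invariant.
\end{theorem}

For instance, among the vector fields of degree $m$ with integer coefficients
of absolute value at most $B$, the proportion having an invariant curve is
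$O(1/B)$.

Theorem~\ref{zariski} comes from degree bounds that allow dicritical
singularities. A singularity is \emph{elementary} if the linear part of $X$
there is not nilpotent. An elementary dicritical singularity has ratio of
eigenvalues $p/q$ for coprime positive integers $p$ and $q$. We call $pq$ its
\emph{height}. Only finitely many ratios have height below a given bound.

\begin{theorem}\label{small}
There is an absolute constant $c$ with the following property. Let $X$ be a
vector field of degree $m\geq2$ on $\IP^2$ with isolated, elementary
singularities. Assume its dicritical singularities have height greater than
$cm^6$. If $X$ leaves some curve invariant, then it leaves invariant an
irreducible nodal curve of degree at most $m+1$.
\end{theorem}

\begin{theorem}\label{all}
There is an absolute constant $c$ with the following property. Let $X$ be a
vector field of degree $m\geq2$ on $\IP^2$ with isolated, elementary
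singularities. Assume its dicritical singularities have height greater than
$cm^4$. Then either $X$ has a Liouvillian first integral, or every irreducible
invariant curve is nodal of degree at most $m+1$.
\end{theorem}

The first alternative in Theorem~\ref{all} cannot be removed; see
Example~\ref{logarithmic}. We do not know whether the degree of the smallest
invariant curve is bounded in terms of $m$ for all vector fields. That
question goes back, as far as we know, to Lins Neto. Theorem~\ref{small}
answers it away from finitely many hypersurfaces.

The closest results for dicritical fields concern fields with a first integral.
Cousin, Lins Neto and Pereira \cite{CLP} found an invariant curve of degree at
most $12(m-1)$ when there is a Liouvillian first integral but no rational one.
Huang, Liu and Zhang \cite{HLZ} recently showed that the existence of a
rational first integral is decidable; as they point out, this gives no bound
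for isolated invariant curves. We use both works to pass from
Theorem~\ref{all} to Theorem~\ref{small}.

The new ingredient is Theorem~\ref{main}. Let $C$ be an irreducible invariant
curve of degree $d$ having a singularity worse than a node at an elementary
dicritical point, with $r$ branches of the form $\xi^q=t_i\eta^p$. The theorem
says that $rpq$ is at most a constant times $md$, unless $X$ has a Liouvillian
first integral. On the other hand, the genus formula forces $r^2pq$ to be
comparable to $d^2$ at some point, once $d$ is large. The two statements
together bound $pq$.

To prove Theorem~\ref{main} we work with the local first integral
$t=\xi^q/\eta^p$, which is transcendental in general. Linear algebra gives a
polynomial expression in $t$ and two of its derivatives that vanishes along the
$r$ branches. If there is no Liouvillian first integral, elimination shows that
it vanishes to bounded order along one of them. Its leading coefficient along
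that branch then has a zero of order about $rpq$, and a Wronskian bounds this
order. The scheme is that of a transcendence proof. It has been used to show
that leaves are algebraic by Bost \cite{Bo} and by Bogomolov and McQuillan
\cite{BM}, among others. Our two zero estimates are simple relatives of
Shidlovskii's lemma \cite{BB} and of Nesterenko's estimates \cite{N}.

\section{Vector fields}

\begin{subsct}\emph{Conventions.}\label{conventions}
Until the proof of Theorem~\ref{zariski}, $X$ is a vector field of degree
$m\geq2$ on $\IP^2$ with finitely many singularities. There are at most
$m^2+m+1$ of them, and $X$ is tangent to a general line at $m$ points, counted
with multiplicity. We write $a\ll b$ if $a\leq cb$ for an absolute constant
$c$.

In affine coordinates $X$ is given by $A\d_x+B\d_y$, where $A$ and $B$ are
coprime polynomials of degree at most $m+1$. We take coordinates with
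$A\neq0$, and put
\[
\IK:=\IC(x,y),\quad\rho:=B/A,\quad\d:=\d_y,\quad\delta:=\d_x+\rho\d_y,
\quad\omega:=dy-\rho\,dx.
\]
Note that $\delta\d=\d\delta-\rho_y\d$.
\end{subsct}

\begin{subsct}\emph{Elementary singularities.}\label{elementary}
Let $P$ be an elementary singularity of $X$. By the theorems of
Poincar\'e--Dulac and Seidenberg, there are two possibilities; see \cite{Br},
Ch.~1. In the first, $P$ lies on at most two invariant branches, which are
smooth and transverse. In the second, $P$ is dicritical, and there are analytic
coordinates $\xi,\eta$ at $P$ in which $X$ is a unit times
\[
p\,\xi\d_\xi+q\,\eta\d_\eta,
\]
for coprime integers $1\leq p\leq q$. We then say that $P$ has \emph{type}
$(p,q)$. The function $t:=\xi^q/\eta^p$ is a local first integral, and the
invariant branches are the two axes and the curves $\xi^q=a\eta^p$ for
$a\in\IC^*$.
\end{subsct}

\begin{subsct}\emph{Liouvillian vector fields.}\label{liouvillian}
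Call $X$ \emph{Liouvillian} if there is a closed rational $1$-form $\alpha$
with $d\omega=\omega\wedge\alpha$. By Singer's theorem \cite{S}, this holds if
and only if $X$ has a Liouvillian first integral. It holds in particular if $X$
has a rational first integral. It also holds if some $a\in\IK$ satisfies
\begin{equation}\label{affine}
\delta a=-\rho_ya-\rho_{yy},
\end{equation}
since we may then take $\alpha:=a\omega-\rho_y\,dx$.

Let $T,U,V$ be indeterminates, and extend $\delta$ to $\IK(T,U,V)$ by
\begin{equation}\label{prolong}
\delta T=0,\quad\delta U=-\rho_yU,\quad\delta V=-2\rho_yV-\rho_{yy}U.
\end{equation}
These are the equations satisfied by $t$, $\d t/t$ and $\d^2t/t$ when
$\delta t=0$.
\end{subsct}

The next lemma is a form of Singer's argument.

\begin{lemma}\label{ideal}
If $\IK(T)[U,U^{-1},V]$ has a non-zero proper ideal $I$ with
$\delta I\subseteq I$, then $X$ is Liouvillian.
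\end{lemma}

\begin{proof}
It is enough to solve \eqref{affine} in $\IK(T,U)$. Indeed, expand a solution
as a Laurent series in $U$, and then in $T$. By \eqref{prolong}, the constant
term is again a solution.

Suppose $I\cap\IK(T)[U,U^{-1}]\neq0$. This ideal is generated by a monic
polynomial $G\in\IK(T)[U]$, of degree $e\geq1$ and constant term $G_0\neq0$.
The polynomial $\delta G+e\rho_yG$ lies in $I$ and has degree less than $e$,
so it is zero. Thus $\delta G_0=-e\rho_yG_0$, and $\d G_0/(eG_0)$ solves
\eqref{affine}.

Otherwise, put $Z:=V/U$, so that $\delta Z=-\rho_yZ-\rho_{yy}$. Now $I$
generates a non-zero proper ideal of $\IK(T,U)[Z]$. Let
$G=Z^e+G_1Z^{e-1}+\cdots$ be its monic generator. As before,
$\delta G=-e\rho_yG$. Comparing the coefficients of $Z^{e-1}$ gives
$\delta G_1=-\rho_yG_1+e\rho_{yy}$. So $-G_1/e$ solves \eqref{affine}.
\end{proof}

\section{Invariant curves}

\begin{subsct}\emph{Numerical characters.}\label{characters}
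Let $C$ be an irreducible invariant curve of degree $d$ and geometric genus
$g$. Let $b$ be the total number of branches of $C$ at its singular points, and
$\mu_P$ its Milnor number at $P$. Let $M$ be the sum of the multiplicities of
all the singular points of $C$, including the infinitely near ones.

Each singular point of $C$ is singular for $X$. The local flows of $X$ lift to
the normalization $\wt C$ and fix the points above the singularities. So $X$
induces a non-zero section of $T_{\wt C}(m-1)$ with at least $b$ zeros, and
\begin{equation}\label{genus}
2g-2+b\leq(m-1)d.
\end{equation}
By the genus formula and Milnor's formula,
$2g-2+b=d(d-3)-\sum(\mu_P-1)$, where $P$ runs through the singular points of
$C$. Hence
\begin{equation}\label{milnor}
d(d-m-2)\leq\sum(\mu_P-1).
\end{equation}
Both inequalities are well known; compare \cite{CL}.
\end{subsct}

For an arbitrary plane curve, $M$ can grow like $d^2$. For an invariant curve
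it grows at most linearly. The computation below is of a kind familiar from
the study of cuspidal curves; see \cite{O}.

\begin{proposition}\label{multiplicities}
We have $M\ll md$.
\end{proposition}

\begin{proof}
Blow up points of the successive strict transforms of $C$, above its singular
points, until the total transform has simple normal crossings. Call $S$ the
resulting surface. Let $m_j$ be the multiplicity of the strict transform at the
$j$-th center, and $e_j\in\{0,1,2\}$ the number of exceptional components
through that center. Write $\sum_e$ for a sum over the $j$ with $e_j=e$. The
sum $\sum_0$ has at most $b$ terms.

The $j$-th blowup adds $(1-e_j)m_j$ to the intersection number of the strict
transform with the reduced exceptional divisor. Hence
\begin{equation}\label{proximity}
\textstyle\sum_2m_j\leq\sum_0m_j.
\end{equation}

Let $\Gamma$ be a general cubic, and $D\subset S$ the reduced total transform
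of $C+\Gamma$. Then $K_S+D$ is linearly equivalent to an effective divisor. For
such a normal-crossings pair, the logarithmic Miyaoka--Yau inequality says that
$(K_S+D)^2\leq3\chi(S-D)$, where $\chi$ is the topological Euler
characteristic; see \cite{Mi}, Thm.~1.1, or \cite{La}, Thm.~0.1. By
\eqref{genus},
\[
\chi(S-D)=3+3d-\chi(C)\leq1+3d+2g+b\ll md.
\]
On the other hand, since $d^2=3d+2g-2+\sum m_j(m_j-1)$,
\begin{align*}
(K_S+D)^2&=d^2-\textstyle\sum(m_j+e_j-2)^2\\
&=3d+2g-2+\textstyle\sum_0(3m_j-4)+\sum_1(m_j-1)-\sum_2m_j.
\end{align*}
Using \eqref{proximity} and $b\ll md$, we get
$\sum_0m_j+\sum_1(m_j-1)\ll md$. By \eqref{proximity} again, $M$ is at most
twice this sum.
\end{proof}

\begin{subsct}\emph{Singularities worse than nodes.}\label{worse}
Let $P$ be a singular point of $C$ which is not an ordinary node. Assume $P$ is
elementary for $X$. Then $P$ is dicritical, say of type $(p,q)$. In the
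coordinates of \ref{elementary}, the curve has an equation
\[
\xi^{\epsilon}\eta^{\epsilon'}\theta_1\cdots\theta_r,
\quad\text{where }\theta_i:=\xi^q-t_i\eta^p.
\]
Here $\epsilon,\epsilon'\in\{0,1\}$, the $t_i$ are distinct and non-zero, and
$r\geq1$. Moreover, $\epsilon'=1$ if $r=p=1$. We claim that
\begin{equation}\label{local}
\mu_P-1\leq3r^2pq,\qquad rpq\leq4d^2,\qquad q\leq2M.
\end{equation}

Indeed, the equation is weighted homogeneous of degree
$w:=rpq+\epsilon p+\epsilon'q$, so $\mu_P=(w/p-1)(w/q-1)$. Thus
$\mu_P-1=w(w-p-q)/(pq)\leq rw\leq3r^2pq$. If $rp\geq2$, then
$\mu_P\geq(rp-1)(rq-1)\geq rpq/4$. If $rp=1$, then $w\geq2q$ and $\mu_P\geq q$.
As $\mu_P\leq d^2$, the second inequality follows. If $p\geq2$, the branch
$\theta_1=0$ has multiplicity $p$ at $\lfloor q/p\rfloor$ successive points, so
$M\geq q/2$. If $p=1$, two smooth branches of $C$ meet with multiplicity $q$,
so $M\geq2q$.
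\end{subsct}

The next proposition is needed only for Theorem~\ref{small}. The inequality
\eqref{hodge} in its proof is a variant of \cite{HLZ}, Thm.~3.1, and we follow
the argument given there.

\begin{proposition}\label{pencil}
If $X$ is Liouvillian and its singularities are elementary, then it leaves
invariant a curve of degree at most $L:=12m(m^2+m+1)$.
\end{proposition}

\begin{proof}
A Liouvillian vector field of degree $m\geq2$ with no rational first integral
has an invariant curve of degree at most $12(m-1)$, by \cite{CLP}, Thm.~A. So
assume there is a rational first integral $f$. By Stein factorization, we may
assume that the general member of the pencil defined by $f$ is irreducible.
Let $D$ be its degree. Suppose every invariant curve has degree greater
than $L$.

The base points of the pencil are dicritical. Over each dicritical point,
perform the minimal sequence of blowups making $t$ a morphism, and call $S$ the
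resulting surface. The exceptional divisor over such a point is a chain. One of
its components is mapped isomorphically onto $\IP^1$ by $t$; so $f$ is locally
a rational function of $t$, and $f\colon S\to\IP^1$ is a morphism. The other
components form two chains, possibly empty, contained in fibers. Each of these
meets the strict transform of just one invariant branch, an axis. The strict
transforms of distinct branches are disjoint.

Let $C_1$ be a component of a reducible member, of degree $d_1$ and
multiplicity $a_1$. Put $\lambda:=a_1d_1/D$. Let $\Sigma$ be the set of
non-dicritical points where $C_1$ meets another component of this member. For
$P\in\Sigma$, let $a_P$ be the multiplicity of that other component. We claim
that
\begin{equation}\label{hodge}
d_1(1-\lambda)\leq m\sum_{P\in\Sigma}a_P.
\end{equation}
Let $Z$ be the part of the fiber of $f$ supported on the strict transform of
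$C_1$ and on the chains meeting it. Then $Z^2=-\nu$, where
$\nu:=a_1\sum a_P$, and $\nu>0$ because the fiber is connected.

Let $\ell$ be a general line. Let $S'$ be the minimal resolution of the
normalization of $S\times_{\IP^1}\ell$, and $\Gamma$ the diagonal section of
$S'\to\ell$. The normal bundle of $\Gamma$ is the restriction to $\ell$ of the
line bundle $\Ocal(1-m)$ spanned by $X$. This is clear where $f$ is a
submersion. At the other points of $\Gamma$, the map $S'\to S$ is a local
isomorphism and $\ell$ is transverse to $X$. So $\Gamma^2=1-m$. Let $H$ be the
pullback to $S'$ of the class of a line, and put $G:=\Gamma-H/D$. Then $G$ has
degree zero on the fibers, and $G^2=1-m-1/D\geq-m$.

For each point $x$ where $\ell$ meets the member, let $e_x$ be the
intersection multiplicity, and $Z_x$ the part of the pullback of $Z$ lying over
$x$. The $Z_x$ are disjoint, and $Z_x^2=-e_x\nu$. Also $G\cdot Z_x$ is
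$e_x(1-\lambda)$ if $x\in C_1$, and $-e_x\lambda$ otherwise. By the Hodge index
theorem,
\[
0\geq\Bigl(G+\sum_x\frac{G\cdot Z_x}{e_x\nu}Z_x\Bigr)^2
=G^2+\frac{D\lambda(1-\lambda)}{\nu}.
\]
This gives \eqref{hodge}.

By our assumption, $D(1-\lambda)>La_P$ for each $P\in\Sigma$. So
\eqref{hodge} yields $d_1<mD\,\#\Sigma/L$. Let $D'$ be the sum of the degrees
of all the components of the reducible members. Each singularity of $X$ is
counted at most twice, whence $D'<D/6$.

Let $k$ be the number of reducible members, and $b_1,\dots,b_l\geq2$ the
multiplicities of the irreducible non-reduced ones. The $b_j$ are pairwise
coprime, as the general member is irreducible. The Riemann--Hurwitz formula for
$f|_\ell$ reads
\[
D'+\sum D/b_j+(2-k-l)D=m+2.
\]
If $k+l\leq2$, we get an invariant curve of degree at most $m+2$. So
$k+l\geq3$. The formula also gives $k+\sum(1-1/b_j)<2+D'/D<13/6$, which forces
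$k=0$. Then $D'=0$, and the $b_j$ must be $2,3,5$. Hence $D=30(m+2)$, and there
is an invariant curve of degree $6(m+2)\leq L$, a contradiction.
\end{proof}

\section{Taylor series and Wronskians}

\begin{subsct}\emph{Taylor series.}\label{taylor}
Keep the notation of \ref{characters}, and assume $C$ is singular. Choose the
affine coordinates so that the line at infinity avoids the singular points of
$C$, and the equation $F$ of $C$ has degree $d$ in $y$. As $C$ is not a line,
neither $A$ nor $\d F$ vanishes on $C$.

Let $\kappa$ be the function field of $C$. The substitution
$(x,y)\mapsto(x|_C,y|_C+z)$ embeds $\IK$ in $\kappa((z))$. A function $h$ with
no pole along $C$ goes to its Taylor series $\sum(\d^jh)|_C\,z^j/j!$. The order
in $z$ is the order along $C$, and $\d$ becomes $d/dz$. Write
$\rho=\sum\rho_jz^j$. Since $C$ is invariant, $\rho_0=dy/dx$ in $\kappa$. So
\begin{equation}\label{deltaz}
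\delta=\frac{d}{dx}+\Bigl(\sum_{j\geq1}\rho_jz^j\Bigr)\frac{d}{dz},
\end{equation}
where $d/dx$ acts on the coefficients.

Let $S$ be obtained from $\IP^2$ by blowing up the singular points of $C$,
including the infinitely near ones. The strict transform of $C$ is $\wt C$. Let
$H$ be the pullback of the line at infinity, and $E$ the effective exceptional
divisor with $K_S\sim E-3H$. Then
\begin{equation}\label{numbers}
E\cdot\wt C=M,\qquad\wt C^2=2g-2+3d-M\geq-M.
\end{equation}
For an effective divisor $\mathfrak a$ on $\wt C$, let
$L(\mathfrak a)\subset\kappa$ be the space of functions with poles bounded by
$\mathfrak a$. Its dimension is at most $\deg\mathfrak a+1$. We write $H$ also
for $H|_{\wt C}$.
\end{subsct}

\begin{lemma}\label{poles}
There is an effective divisor $\dd$ on $\wt C$, with $\deg\dd\ll md$, having
the following property. If $n,k\geq0$, and $h\in\IK$ has poles on $S$ bounded
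by $n\wt C+kH$, then
\[
z^nh=\sum_{j\geq0}h_jz^j\quad\text{with }h_j\in L\bigl(kH+(n+j)\dd\bigr).
\]
\end{lemma}

\begin{proof}
At a point $o\in\wt C$, let $s,\lambda,e$ be local equations on $S$ for
$\wt C$, $H$ and $E+H$. The vector field $\d$ is regular on $\IP^2$, and $E$ is
the Jacobian divisor of $S\to\IP^2$. So $e\d$ is regular at $o$, and by
induction $\d^j\Ocal_{S,o}\subseteq e^{-2j}\Ocal_{S,o}$. The restrictions of
the functions $e\,\d s$ patch to a non-zero section of
$\Ocal_S(\wt C+E+H)|_{\wt C}$. Its divisor $\mathfrak z$ has degree $2g-2+4d$.
Put
\[
\dd:=\mathfrak z+3(E+H)|_{\wt C}.
\]
Then $\deg\dd\ll md$ by \eqref{genus} and Proposition~\ref{multiplicities}.

Let $\mathcal R$ be the ring of series $\sum a_jz^j\in\kappa[[z]]$ such that
$\ord_oa_j\geq-j\ord_o\dd$ for all $j$. Its members with $a_0=1$ are units. Put
$\epsilon:=\ord_o(e|_{\wt C})$ and $\zeta:=\ord_o\mathfrak z$, so that
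$\ord_o\dd=\zeta+3\epsilon$. The $j$-th Taylor coefficient of an element of
$\Ocal_{S,o}$ has order at least $-2j\epsilon$. In particular,
$\Ocal_{S,o}\subseteq\mathcal R$.

Write $\lambda=\lambda_0+\cdots$ and $s=s_1z+\cdots$. Then
$\ord_o\lambda_0\leq\epsilon$ and $\ord_os_1=\zeta-\epsilon$. Hence, for
$j\geq1$, the $j$-th coefficients of $\lambda/\lambda_0$ and $s/(s_1z)$ have
order at least $-(2j+1)\epsilon-\zeta$. So these two series are units of
$\mathcal R$. As $h\in s^{-n}\lambda^{-k}\Ocal_{S,o}$, we get
$z^nh\in s_1^{-n}\lambda_0^{-k}\mathcal R$, which gives the assertion at $o$.
\end{proof}

In the next lemma, the \emph{degree} of an element of $\kappa$ is its number
of poles on $\wt C$, and a prime denotes $d/dx$. A local parameter $\tau$ at a
point of $\wt C$ is used to embed $\kappa$ in $\IC((\tau))$.

\begin{lemma}\label{wronskian}
Let $N\geq\max(d,g)$. Let $\Lambda$ be a $\nu\times\nu$ matrix and $a$ a row
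vector of length $\nu$, with entries in $\kappa$ of degree at most $N$. Let
$Y\in\mathrm{GL}_\nu(\IC((\tau)))$ satisfy $Y'=\Lambda Y$. Assume the entries
of $Y$ and $Y^{-1}$ have order at least $-N$. Then every non-zero
$\IC$-linear combination of the entries of $aY$ has order at most $c_\nu N$,
where $c_\nu$ depends only on $\nu$.
\end{lemma}

\begin{proof}
In this proof the constants implied by $O(N)$ depend on $\nu$. For
$h\in\kappa$ we have $\deg h'\leq2\deg h+2g+2d$. For $h\in\IC((\tau))$ we have
$\ord h'\geq\ord h-d$. Put $a_0:=a$ and $a_{j+1}:=a_j'+a_j\Lambda$. Then $a_jY$
is the $j$-th derivative of $aY$, and for $j<\nu$ the entries of $a_j$ have
degree $O(N)$.

Let $h_1$ be the given combination. Complete it to a basis $h_1,\dots,h_l$ of
the $\IC$-span of the entries of $aY$, and let $\Delta\neq0$ be the Wronskian
of this basis. Each $h_j$ has order at least $-2N$, so
\[
\ord\Delta\geq\ord h_1-O(N).
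\]
Let $\mathbf a$ be the matrix with rows $a_0,\dots,a_{l-1}$. The matrix
$\mathbf aY$ has rank $l$, and its maximal minors are constant multiples of
$\Delta$. Thus $\mathbf a$ has a non-zero maximal minor $\Delta_0\in\kappa$.
Applying the Cauchy--Binet formula to $\mathbf a=(\mathbf aY)Y^{-1}$, we get
\[
\ord\Delta-lN\leq\ord\Delta_0\leq\deg\Delta_0=O(N).\qedhere
\]
\end{proof}

\section{The main theorem}

\begin{theorem}\label{main}
There is an absolute constant $c_0$ with the following property. Let $X$ be a
vector field of degree $m\geq2$ on $\IP^2$ with finitely many singularities,
and $C$ an irreducible invariant curve of degree $d$. Let $P$ be an elementary
dicritical singularity of $X$, of type $(p,q)$, at which $C$ has a singularity
other than an ordinary node. Let $r$ be the number of branches of $C$ at $P$
other than the axes. If $X$ is not Liouvillian, then
\[
rpq\leq c_0md.
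\]
\end{theorem}

\begin{proof}
By \eqref{local} we may assume $d\geq m$. We use the notation of \ref{worse}
and \ref{taylor}. By \eqref{genus}, \eqref{local} and
Proposition~\ref{multiplicities}, each of $g$, $M$ and $q$ is $\ll md$.

Let $\Ocal:=\IC\{\xi,\eta\}$, and put
\[
t:=\xi^q/\eta^p,\qquad u:=\d t/t,\qquad v:=\d^2t/t.
\]
As $\d$ is holomorphic at $P$,
\begin{equation}\label{derivatives}
\d^jt\in t\,(\xi\eta)^{-j}\Ocal\quad\text{for all $j\geq0$.}
\end{equation}
The forms $A\,dy-B\,dx$ and $q\eta\,d\xi-p\xi\,d\eta=\xi\eta\,dt/t$ differ by a
unit of $\Ocal$. So
\begin{equation}\label{u}
u=(\text{unit})\cdot A/(\xi\eta).
\end{equation}

Parametrize the branch $\theta_i=0$ by $\xi=t_i^{1/q}\tau^p$ and
$\eta=\tau^q$. This embeds $\kappa$ in $\IC((\tau))$. Taylor expansion along
the branch embeds the fraction field of $\Ocal$ in $\IC((\tau))((z))$,
extending the embedding of $\IK$ in $\kappa((z))$. The order in $z$ is the
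order along the branch, and \eqref{deltaz} still holds. The expansions of
$t,u,v$ are power series in $z$, and that of $t$ has constant term $t_i$.

\smallskip
\emph{Step 1: The auxiliary polynomial.} Put $W:=1000$. For an integer
$k\geq0$, let $\mathcal V\subset\IK$ be the space of functions with poles on
$S$ bounded by $7\wt C+kH$. We claim that, for some $k\ll m$, there is a
non-zero polynomial $Q(T,U,V)$ with coefficients in $\mathcal V$, of degree at
most $7r$ in $T$ and total degree at most $W$ in $U,V$, such that
\[
\Phi:=Q(t,u,v)
\]
vanishes to order at least $8$ along each branch $\theta_i=0$.

By Taylor's formula, along the $i$-th branch we have
\[
t\,(1-zu+z^2v/2)\equiv t_i\mod z^3.
\]
With a new indeterminate $Z$, expand
\[
z^7Q\Bigl(\frac{t_i+Z}{1-zU+z^2V/2},U,V\Bigr)
=\sum_{j,l\geq0}G_{i,j,l}(U,V)\,z^jZ^l.
\]
It suffices to make $G_{i,j,l}=0$ for all $i$ whenever $j+3l<15$. There are
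$45$ such pairs $(j,l)$. For each of them, $G_{i,j,l}$ has degree at most
$W+14$, and by Lemma~\ref{poles} its coefficients lie in $L(kH+21\dd)$. So the
number of $\IC$-linear conditions on $Q$ is at most
\[
45r\binom{W+16}{2}(kd+21\deg\dd+1)
\leq47r\binom{W+2}{2}(kd+21\deg\dd+1).
\]

Now, $H^2(S,\Ocal_S(7\wt C+kH))=0$ by Serre duality. By Riemann--Roch and
\eqref{numbers}, $\dim\mathcal V\geq7kd-28M$. So the polynomials $Q$ under
consideration form a space of dimension at least
\[
49r\binom{W+2}{2}(kd-4M).
\]
Since $M$ and $\deg\dd$ are $\ll md$, this exceeds the number of conditions for
some $k\ll m$. The claim is proved.

Let $n_i\geq8$ be the order of $\Phi$ along $\theta_i=0$, with $n_i=\infty$ if
$\Phi=0$. Put $n:=\min n_i$.

\smallskip
\emph{Step 2: We have $n\ll1$.} Put $Q_0:=F^7Q$ and
$Q_{j+1}:=A^3\delta Q_j$, with $\delta$ as in \eqref{prolong}. Put
$e:=\binom{W+2}{2}$. The polynomials $Q_0,\dots,Q_e$ lie in
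$\IC[x,y,T,U,V]$. They have degree at most $7r$ in $T$, at most $W$ in $U,V$,
and $\ll d$ in $x,y$. Substituting $t,u,v$ for $T,U,V$ commutes with $\delta$,
and $A\delta$ is a holomorphic vector field tangent to the branches. So each
$Q_j(t,u,v)$ has order at least $n$ along each branch.

The polynomials $Q_0,\dots,Q_e$ are linearly dependent over $\IK(T)$. Hence
their span is stable under $\delta$, and so is the ideal they generate in
$\IK(T)[U,U^{-1},V]$. By Lemma~\ref{ideal}, this is the unit ideal. By the
effective Nullstellensatz \cite{K}, there is an identity
$U^\nu=\sum G_jQ_j$ with $G_j\in\IK(T)[U,V]$, where $\nu$ and the degrees of
the $G_j$ are bounded in terms of $W$ alone. View the identity as a linear
system of bounded size in the coefficients of the $G_j$. Cramer's rule gives a
non-zero $R\in\IC[x,y,T]$, of degree $\ll r$ in $T$ and $\ll d$ in $x,y$, such
that
\[
RU^\nu\in(Q_0,\dots,Q_e)\subseteq\IC[x,y,T,U,V].
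\]

For $G\in\IC[x,y,T]$, let $o_i(G)$ be the order of $G(x,y,t)$ along the $i$-th
branch, and put $o(G):=\sum o_i(G)$. By \eqref{u}, the function $u$ has order
zero along each branch. Thus $o(R)\geq rn$. We bound $o(G)$ for each
irreducible factor $G$ of $R$. Let $\alpha$ be the degree of $G$ in $x,y$, and
$\beta$ its degree in $T$.

If $\alpha=0$, then $o(G)\leq1=\beta$, because $t-t_i$ has order $1$ along the
$i$-th branch and order $0$ along the others. If $\beta=0$, then $o(G)=0$
unless $G$ is a multiple of $F$; in any case $o(G)\leq r\alpha/d$.

Suppose $\alpha,\beta>0$, and put $G^*:=A\delta G$. If $G$ divided $G^*$, the
quotient would not involve $T$. The ratios of the coefficients of $G$, viewed
as a polynomial in $T$, would then be first integrals. They are not all
constant, because $G$ is irreducible, so $X$ would be Liouvillian. Hence $G$
and $G^*$ cut out curves with no common component on the surface
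$\IP^1\times\IP^1$ over $\IC(x)$ with coordinates $y,T$. Their intersection
number is at most $\beta(2\alpha+m)$.

The equations $F=T-t_i=0$ define a closed point of degree $d$ of this surface.
Setting $T=t$ maps its local ring to the discrete valuation ring
$\Ocal_{(\theta_i)}$. The map sends $F$ to a uniformizer, and $G$ and $G^*$ to
elements of order at least $o_i(G)$. So $F^j$ is not in the ideal $(G,G^*)$ of
the local ring for $j<o_i(G)$, and the intersection multiplicity at this point
is at least $o_i(G)$. Therefore $d\,o(G)\leq\beta(2\alpha+m)\ll\beta d$.

In all cases $o(G)\ll\beta+r\alpha/d$. Adding over the factors of $R$, with
their multiplicities, we get $rn\leq o(R)\ll r$. So $n\ll1$. In particular,
$\Phi\neq0$.

Fix $i$ with $n_i=n$. Let $\varphi\in\IC((\tau))$ be the coefficient of $z^n$
in the expansion of $\Phi$ along the $i$-th branch. It is non-zero.

\smallskip
\emph{Step 3: A lower bound for $\ord\varphi$.} The coefficients of $Q$ lie in
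$F^{-7}\Ocal$. So, by \eqref{derivatives} and unique factorization in $\Ocal$,
\[
\Phi=\frac{\theta_1^{n_1}\cdots\theta_r^{n_r}\,\Psi}
{\eta^{7rp}(\xi\eta)^{2W+7}}\quad\text{with $\Psi\in\Ocal$.}
\]
We obtain $\varphi$ by replacing $\theta_i$ with $\d\theta_i$ in this formula
and restricting to the branch. There $\xi$ and $\eta$ have orders $p$ and $q$,
each $\theta_j$ with $j\neq i$ has order $pq$, and $\d\theta_i$ has order at
least $pq-q$. Hence
\[
\ord\varphi\geq pq\sum n_j-nq-7rpq-(2W+7)(p+q).
\]
As $n_j\geq8$ for every $j$, we get
\begin{equation}\label{lower}
\ord\varphi\geq rpq-(n+4W+14)q.
\end{equation}

\smallskip
\emph{Step 4: An upper bound for $\ord\varphi$.} Write
$t=t_i+\sum_{j\geq1}f_jz^j$ along the $i$-th branch, and put $J:=n+9$. The
coefficient of $z^j$ in $t^au^bv^{b'}$ is a polynomial in $f_1,\dots,f_{j+2}$
with complex coefficients, of degree at most $j+b+b'$, whatever $a$ is. So, by
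Lemma~\ref{poles}, $\varphi$ is a polynomial in $f_1,\dots,f_J$ of degree at
most $n+7+W$, with coefficients in $L(kH+(n+14)\dd)$. These coefficients have
degree $\ll md$.

By \eqref{deltaz}, if a series $\sum_{j\geq1}h_jz^j$ is killed by $\delta$,
then
\begin{equation}\label{system}
h_j'=-\sum_{l=1}^jl\,\rho_{j-l+1}h_l\quad\text{for $j=1,\dots,J$.}
\end{equation}
The function $\rho_j$ is the restriction to $C$ of a quotient of polynomials of
degree at most $(j+1)(m+1)$. So the coefficients of this system have degree
$\ll md$.

The series $(t-t_i)^l$, for $l=1,\dots,J$, give $J$ solutions of
\eqref{system}. They are the columns of a triangular matrix $Y_0$, with first
column $(f_1,\dots,f_J)$ and diagonal $f_1,f_1^2,\dots,f_1^J$. By
\eqref{derivatives}, $\ord f_j\geq-2jq$. By \eqref{u} and B\'ezout's theorem,
$\ord f_1\leq(m+1)d$. Hence the entries of $Y_0$ and $Y_0^{-1}$ have order at
least $-N_0$, for some $N_0\ll md$.

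Let $Y$ be the direct sum of the symmetric powers of $Y_0$ of degrees
$0,\dots,n+7+W$. It is a fundamental matrix for the linear system satisfied by
the monomials of these degrees in $h_1,\dots,h_J$. The column of the monomials
in $f_1,\dots,f_J$ is a $\IC$-linear combination of the columns of $Y$. By
Step~2, the size of $Y$ is bounded by an absolute constant. So
Lemma~\ref{wronskian} applies to $\varphi$ with $N\ll md$, and gives
$\ord\varphi\ll md$.

Combining this with \eqref{lower} and $q\ll md$, we get $rpq\ll md$.
\end{proof}

\begin{proof} (Theorem~\ref{all})
We may assume $c_0\geq1$. Put $c:=12c_0^2$. Assume $X$ is not Liouvillian, and
let $C$ be an irreducible invariant curve of degree $d$. An ordinary node
contributes nothing to \eqref{milnor}. At any other singular point $P$ of $C$,
\eqref{local} and Theorem~\ref{main} give
\[
\mu_P-1\leq\frac{3(rpq)^2}{pq}\leq\frac{3c_0^2m^2d^2}{cm^4}=\frac{d^2}{4m^2}.
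\]
There are at most $m^2+m+1\leq2m^2$ such points. So $d(d-m-2)\leq d^2/2$, and
$d\leq2m+4\leq4m$. If such a point existed, Theorem~\ref{main} would now give
$pq\leq4c_0m^2<cm^4$, against the hypothesis. Hence $C$ is nodal, and
$d\leq m+1$ by \cite{CL}, Thm.~1 and the remark after it, p.~891.
\end{proof}

\begin{proof} (Theorem~\ref{small})
Put $c:=\max(12c_0^2,1764)$. If $X$ is not Liouvillian, apply
Theorem~\ref{all}. Otherwise, Proposition~\ref{pencil} gives an irreducible
invariant curve of degree $d\leq21m^3$. By \eqref{local}, a singular point of
it other than an ordinary node would be dicritical of height at most
$4d^2\leq1764m^6$. So the curve is nodal, and $d\leq m+1$ by \cite{CL}.
\end{proof}

\begin{proof} (Theorem~\ref{zariski})
Let $c$ be as in Theorem~\ref{small}. Remove from
$H^0(\IP^2,T_{\IP^2}(m-1))$ the fields having a zero whose linear part
$\Lambda$ satisfies
\[
\det\Lambda=0\quad\text{or}\quad pq\,(\mathrm{tr}\,\Lambda)^2=(p+q)^2\det\Lambda
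\]
for some positive integers $p,q$ with $pq\leq cm^6$. Remove also the fields
with an invariant curve of degree at most $m+1$. As $\IP^2$ and the spaces of
curves of a given degree are projective, we have removed finitely many Zariski
closed sets, all defined over $\mathbf Q$. The remaining fields satisfy the
hypotheses of Theorem~\ref{small}, so they have no invariant curve.

It remains to exhibit one of them. Jouanolou's field, given in homogeneous
coordinates by
\[
x_1^m\d_{x_0}+x_2^m\d_{x_1}+x_0^m\d_{x_2},
\]
has no invariant curve \cite{J}. At each of its zeros, the eigenvalues are, up
to a common non-zero factor, $m\zeta-1$ and $m\bar\zeta-1$, where $\zeta$ is a
primitive cube root of unity. They are non-zero and their ratio is not real. So
this field was not removed.
\end{proof}

\begin{example}\label{logarithmic}
Let $\ell_1,\dots,\ell_{m+2}$ be linear forms defining lines in general
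position, and $a_1,\dots,a_{m+2}$ integers with sum zero and no common factor.
The form $\sum a_j\,d\ell_j/\ell_j$ defines a vector field with first integral
$\prod\ell_j^{a_j}$. At the point $\ell_i=\ell_j=0$ the ratio of eigenvalues is
$-a_i/a_j$. If $(a_j)$ avoids a certain proper Zariski closed set, the field
has degree $m$, its singularities away from the lines are non-degenerate
critical points of the first integral, and the hypotheses of
Theorem~\ref{small} hold. The general member of the pencil is irreducible of
degree $\sum|a_j|/2$, which can be arbitrarily large. So the Liouvillian
alternative in Theorem~\ref{all} is needed, and Theorem~\ref{small} can only
bound the smallest invariant curve.
\end{example}

\begin{remark}
Each step in the proof of Theorem~\ref{main} is effective, but we have not
tried to make $c_0$ small. Since $r\leq d$, the theorem says nothing at a point
of height at most $c_0m$. This is why finitely many ratios of eigenvalues are
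left out of Theorems~\ref{small} and~\ref{all}. We do not know whether, for an
arbitrary vector field of degree $m$, an irreducible invariant curve whose
degree is large enough in terms of $m$ forces a Liouvillian first integral.
\end{remark}

\end{document}
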